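# Critical exponents for an infection carried by random walks in five or more dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine critical exponents for the infection model of Kesten and Sidoravicius. Healthy and infected particles perform independent simple random walks on $\mathbb Z^d$ with a common jump rate, starting from a Poisson field of healthy particles of density $\mu$ and one infected particle. The infection is transmitted when one particle jumps onto another, and infected particles recuperate at rate $\lambda$. We show that for every $d\ge5$ and all small $\mu$ the phase transition in $\lambda$ has mean-field exponents. Below the critical rate $\lambda_c$ the survival probability is of order $\lambda_c-\lambda$. At $\lambda_c$ the infection lasts until time $t$ with probability of order $1/t$, and its total size exceeds $v$ with probability of order $v^{-1/2}$. Above $\lambda_c$ its mean size is of order $1/(\lambda-\lambda_c)$. The main tool is an approximate factorization of connection probabilities, which replaces the independence that this slowly mixing medium lacks.

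## 1. Introduction

In [KSb] Kesten and Sidoravicius proved that an infection carried by independent random walks has a phase transition in the recuperation rate. Here we describe how this transition takes place when $d\ge5$ and the population is dilute.

We first fix the model. At time $0$ the sites of $\mathbb Z^d$ hold independent Poisson numbers, with mean $\mu$, of healthy particles ($A$-particles). One infected particle ($B$-particle) $\rho_0$ is added at the origin. All particles perform independent continuous time simple random walks with jump rate $D$. An $A$-particle becomes a $B$-particle when it jumps onto a $B$-particle or a $B$-particle jumps onto it. Each $B$-particle returns to type $A$ at rate $\lambda$.

Let $\xi_t$ be the set of $B$-particles at time $t$, so that $\xi_0=\{\rho_0\}$. Put
$$
\theta_\lambda(t)=P\{\xi_t\ne\emptyset\},\qquad m_\lambda(t)=E|\xi_t|,\qquad V=\int_0^\infty|\xi_t|\,dt .
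$$
The survival probability is $\theta_\lambda(\infty)=\lim_{t\to\infty}\theta_\lambda(t)$. Theorem 1 of [KSb] states that $\lambda_c=\sup\{\lambda:\theta_\lambda(\infty)>0\}$ lies in $(0,\infty)$. We write $q_d$ for the probability that simple random walk never returns to its starting point.

**Theorem 1.** *Let $d\ge5$ and $D>0$. There is a $\mu_0=\mu_0(d,D)>0$ such that for $0<\mu\le\mu_0$ the following hold, with constants $0<C_1\le C_2<\infty$ which depend on $d,D,\mu$ only.*

*(a) For $0\le\lambda\le\lambda_c$ and $0\le t\le\infty$,*
$$
C_1\Big(\lambda_c-\lambda+\frac1{1+t}\Big)\le\theta_\lambda(t)\le C_2\Big(\lambda_c-\lambda+\frac1{1+t}\Big).\tag{1.1}
$$

*(b) For $\lambda_c\le\lambda\le2\lambda_c$ and $0\le t<\infty$,*
$$
\tfrac12e^{-(\lambda-\lambda_c)t}\le m_\lambda(t)\le4e^{-(\lambda-\lambda_c)t/2}.\tag{1.2}
$$

*(c) For $\lambda=\lambda_c$ and $v\ge0$,*
$$
C_1(1+v)^{-1/2}\le P\{V>v\}\le C_2(1+v)^{-1/2}.\tag{1.3}
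$$

*Moreover, $\lambda_c/\mu\to2Dq_d$ and $\sup_t|m_{\lambda_c}(t)-1|\to0$ as $\mu\downarrow0$.*

**Remark 1.** Integration of (1.2) shows that $EV$ is of order $1/(\lambda-\lambda_c)$. In the usual notation the theorem therefore gives $\beta=\gamma=\nu_\parallel=1$ and $\delta=2$, together with the decay $1/t$ of the critical survival probability. These are the values for a branching process.

With a finite transmission rate the model is known in physics as the diffusive epidemic process. The renormalization calculations of [KSS] and [WOH] give it upper critical dimension four. Below four they predict exponents which differ even from those of the contact process, because particles are conserved. The condition $d\ge5$ should thus be optimal.

**Remark 2.** Without recuperation, linear spread and a shape theorem were proved in [KSa] and [KSc]. Linear spread for unequal jump rates is due to Dauvergne and Sly [DSa]. With recuperation, Baldasso and Stauffer [BS] proved local survival for small $\lambda$. Survival and extinction in related models are studied in [GS], [DSb], [HUVV], [BHO] and [G]. We know of no earlier determination of a critical exponent for any of these models.

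For oriented percolation and the contact process, mean-field behavior was obtained by the lace expansion [NY], [S], [HS], [HH]. Those results need a small parameter, supplied by a high dimension or a long range. Our walks are nearest neighbor walks, and the small parameter is $\mu$.

**Remark 3.** We prove nothing for $d\le4$ or for densities which are not small. We also do not identify the exponent for the spatial spread of the infection. In that direction we obtain only the bound (4.2).

The main difficulty is the memory of the medium. A particle which has recuperated stays in the system and can carry the infection again much later. Connections over disjoint time intervals are therefore positively correlated. The Markov property of the infected set, and the resulting submultiplicativity of the two-point function, are not available.

Section 2 describes the process by infection paths. Section 3 is the core of the paper. There we cut a family of infection paths at just enough places that different pieces use different particles, and we sum over the possible cuts. In Section 4 we deduce that the two-point function is nearly a convolution semigroup, locate a rate $\lambda_*$ at which $m_{\lambda_*}$ stays close to $1$, and treat $\lambda\ge\lambda_*$. Section 5 proves survival for $\lambda<\lambda_*$ by comparing two correlated copies of the process at $\lambda_*$. This shows that $\lambda_*=\lambda_c$. The upper bound in (1.1) is proved in Section 6.

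Several ingredients have antecedents. The Mecke and BK inequalities are combined to bound diagrams for a Poisson model in [HHLM]. The idea of replacing the lace expansion by a bootstrap on two-sided approximate convolution inequalities comes from Duminil-Copin and Panis [DP]. Section 5 is a second moment argument in the spirit of [CD]. The use of the Cauchy–Schwarz inequality in Lemma 14 follows O'Donnell and Servedio [OS].

From now on $d\ge5$. The letter $K$ denotes a finite constant, and $\varepsilon$ a positive function of $\mu$ which tends to $0$ as $\mu\downarrow0$. Both may change from line to line. They may depend on $d$, $D$ and the constant $L$ of (3.6), which will be fixed in terms of $d$ and $D$ in Lemma 11. They never depend on $\lambda$ or on time variables, and $K$ does not depend on $\mu$. All statements are for sufficiently small $\mu$. We write $\|\cdot\|$ for the maximum norm on $\mathbb R^d$, and we often omit the subscript $\lambda$.

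## 2. Infection paths

A *particle* consists of a path $\gamma:[0,\infty)\to\mathbb Z^d$ and a set of *marks*, which are its potential recuperation times. Let $P_x$ be the law of a walk started at $x$ together with independent Poisson marks of rate $\lambda$, and let $Q=\sum_xP_x$. The initially healthy particles form a Poisson process $\omega$ with intensity $\mu Q$. The particle $\rho_0$ has law $P_0$ and is independent of $\omega$.

We have $Q\{\gamma(s)=x\}=1$ for all $s$ and $x$. Given $\gamma(s)=x$, the parts of $\gamma$ before and after $s$ are independent, and the first is a time reversed walk. The transition function $p_t$ of the walk satisfies
$$
\|p_t\|_\infty\le K(1+t)^{-d/2}\le K(1+t)^{-9/4}.\tag{2.1}
$$

Two particles *meet* at time $s$ if one of them jumps at $s$ to the site of the other. An *infection path* from $(\rho,s)$ to $(\sigma,t)$ consists of times $s=s_0<\dots<s_{n+1}=t$ and particles $\rho=\gamma_0,\dots,\gamma_n=\sigma$, such that $\gamma_{i-1}$ and $\gamma_i$ meet at $s_i$, and $\gamma_i$ has no mark in $[s_i,s_{i+1}]$. We call $s_1,\dots,s_n$ the *switches* of the path, $[s_i,s_{i+1}]$ a *stint* of $\gamma_i$, and $\gamma_i$ the *carrier* during this stint. A particle may have several stints.

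We write $(\rho,s)\to(\sigma,t)$ if such a path exists. These are the genealogical paths of [KSb], and $\xi_t=\{\sigma:(\rho_0,0)\to(\sigma,t)\}$. Almost surely no two jumps or marks are simultaneous, and none occurs at a given deterministic time.

We use three facts about Poisson processes.

* The multivariate Mecke equation [LPa, Theorem 4.4]. We apply it both to $\omega$ and to the jumps of a particle, which occur at rate $D/(2d)$ in each direction.
* The Harris–FKG inequality [LPa, Theorem 20.4]: increasing functions of $\omega$ are nonnegatively correlated.
* The BK inequality [B]: if $\mathcal W_1,\dots,\mathcal W_n$ are measurable families of finite sets of particles, then the probability that $\omega$ contains pairwise disjoint members of $\mathcal W_1,\dots,\mathcal W_n$ is at most $\prod_iP\{\omega\text{ contains a member of }\mathcal W_i\}$.

To obtain the last statement from the theorem of [B] on marked Poisson processes, keep only the particles which start in a finite box, use independent uniform labels as their locations, and let the box grow.

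Let $\tau_t(x)$ be the expected number of $B$-particles at $x$ at time $t$. Thus $\|\tau_t\|_1=m(t)$. By the Mecke equation $\tau_t=\tau_t^=+\tau_t^{\ne}$, where
$$
\begin{aligned}
\tau_t^=(x)&=P\{\rho_0\in\xi_t,\ \rho_0(t)=x\},\\
\tau_t^{\ne}(x)&=\mu\int_{\{\sigma(t)=x\}}P\{(\rho_0,0)\to(\sigma,t)\text{ in }\omega\cup\{\rho_0,\sigma\}\}\,Q(d\sigma).
\end{aligned}\tag{2.2}
$$

**Lemma 2.** *The function $m_\lambda(t)$ is continuous in $t$. For $h\ge0$,*
$$
e^{-ht}m_\lambda(t)\le m_{\lambda+h}(t)\le m_\lambda(t)\le e^{2D\mu t},\tag{2.3}
$$
$$
\|\tau_t-p_t\|_1\le\lambda t+e^{2D\mu t}-1.\tag{2.4}
$$
*There is a function $R(t)$, independent of $\mu$, with $R(t)/t\to2Dq_d$ as $t\to\infty$, such that*
$$
0\le m_0(t)-1-\mu R(t)\le e^{2D\mu t}-1-2D\mu t.\tag{2.5}
$$

*Proof.* For $\lambda=0$, a path with the fewest switches has distinct carriers. A particle meets new particles at mean rate $2D\mu$. By the Mecke equation, the expected number of paths from $(\rho_0,0)$ to time $t$ with $n$ switches and distinct carriers is therefore $(2D\mu t)^n/n!$ (compare [KSa, Theorem 1]). This gives the last bound in (2.3).

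It follows that only finitely many particles and infection paths are relevant up to time $t$, and continuity in $t$ follows by dominated convergence. The other bounds in (2.3) hold because additional marks of rate $h$ spare a given path with probability $e^{-ht}$. For (2.4), use $e^{-\lambda t}p_t\le\tau_t^=\le p_t$ and $\|\tau_t^{\ne}\|_1\le m_0(t)-1$.

Let $\mu R(t)$ be the expected number of particles which meet $\rho_0$ by time $t$. The count of paths with $n\ge2$ gives (2.5). Two particles meet when their difference, a walk of rate $2D$, jumps to $0$. Hence $R(t)$ differs by at most $1$ from the expected number of sites visited by such a walk up to time $t$. This number is asymptotic to $2Dq_dt$ by [DE]. ∎

For $0<u<t$, call $\rho\in\xi_u$ an *ancestor* of $\sigma\in\xi_t$ if $(\rho,u)\to(\sigma,t)$. Let $n_u(\sigma)\ge1$ be the number of ancestors of $\sigma$ at time $u$. Let $Y_u$ be the number of $\rho\in\xi_u$ which are ancestors of some $\sigma\in\xi_t$. The dependence on $t$ is suppressed.

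**Lemma 3.** $E\sum_{\sigma\in\xi_t}n_u(\sigma)\ge m(u)m(t-u)$.

*Proof.* The left side equals $E\sum_\rho I[\rho\in\xi_u]\,|\{\sigma:(\rho,u)\to(\sigma,t)\}|$. For $\rho\ne\rho_0$, apply the Mecke equation to $\rho$ and disallow the use of $\rho_0$ in the second factor. Given $\rho$ and $\rho_0$, both factors are increasing in $\omega$, so the Harris–FKG inequality applies. The same is true of the term $\rho=\rho_0$.

The conditional mean of the first factor involves $\rho$ only up to time $u$. That of the second involves only the part of $\rho$ after $u$, and it averages to $m(t-u)$ whatever the value of $\rho(u)$. ∎

## 3. Cutting a system of paths into independent pieces

In this section $\lambda\le16D\mu$. We estimate the probability of finding a main infection path together with some side paths.

Section 5 will need slightly more generality. Particles may carry independent Poisson marks of several kinds, with total rate at most $16D\mu$. The main path must avoid certain kinds of marks and the side paths must avoid certain kinds, in each case of total rate $\lambda$. Thus $\tau$ is the two-point function for both.

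Two paths have *contact* at time $s$ if some particle carries each of them either just before or just after $s$. For two paths from $(\rho_0,0)$ to time $t$, the contact times form a closed set. The components of its complement in $[0,t]$ are called *excursions*.

A *frame* on $[0,t]$ consists of $k\ge0$ intervals $(a_j,b_j)$ with
$$
0=b_0<a_1<b_1\le a_2<\dots<b_k<t,\qquad b_j-b_{j-1}\ge1/\mu\quad(2\le j\le k),\tag{3.1}
$$
and possibly one further interval $(a_{k+1},t]$ with $a_{k+1}\ge b_k$ and $a_{k+1}>0$. The times $a_j,b_j$ with $j\ge1$ are the *frame times*. An interval of length less than $1/\mu$ contains at most three of them.

Consider a main path from $(\rho_0,0)$ to time $t$, together with one side path over each interval of a frame. The first $k$ side paths are called *loops*. The one over $(a_{k+1},t]$ is the *fork*. We allow one deterministic time $u$ to be *pinned* on one of the paths.

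The frame times are called *frame vertices*, and the other switches of the paths are *ordinary vertices*. The particles *at* an ordinary vertex are the outgoing and the incoming carrier. The particles at a frame vertex are all those which carry a path just before or just after that time. There are between two and four of them.

A *gap* is an interval of positive length between two consecutive stints of the same particle, on the same path or on different paths. It is *marked* if the particle has a mark of any kind in it. We call the collection of paths a *system* if the following three conditions hold.

**(S1)** No side path has contact with the main path inside its frame interval.

**(S2)** At each frame vertex one of the particles at that vertex jumps, and after the jump all of them occupy the same site.

**(S3)** If $v_0<v_1<v_2$ are ordinary vertices, and there are unmarked gaps from $v_0$ to $v_1$ and from $v_1$ to $v_2$, then $(v_0,v_2)$ contains a pinned time.

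By (S1), the stints of one particle do not overlap. Also, distinct vertices occur at distinct times, since simultaneous switches share the jumping particle. Every gap begins and ends at a vertex.

Call a path *minimal* if it has the fewest switches among the paths with the same endpoints. If the path is pinned at $u$, we compare it only with paths which also have the same carrier at time $u$.

**Lemma 4.** *A minimal path from $(\rho_0,0)$ to time $t$ is a system with empty frame. Let $\Gamma,\Gamma'$ be two such paths, at most one of them pinned. Choose some of their excursions which form a frame, including an excursion containing $u$ if $\Gamma'$ is pinned. Then $\Gamma$, together with the restrictions of $\Gamma'$ to these excursions, is a system.*

*Proof.* (S1) holds by definition.

For (S2), let $a$ be the left endpoint of an excursion. Let $\beta,\beta'$ be the carriers of $\Gamma$ before and after $a$, and let $\alpha,\alpha'$ be those of $\Gamma'$. Then $\alpha'\ne\beta'$. If $\alpha'=\beta$, then $\beta$ and $\beta'$ meet at $a$. Otherwise the contact at $a$ forces $\alpha\in\{\beta,\beta'\}$, and $\alpha$ meets $\alpha'$ at $a$. Since $\beta$ and $\beta'$ are equal or meet at $a$, in both cases the jumper is among $\beta,\beta',\alpha'$, and these particles end on one site. At a right endpoint the same argument applies with the primes interchanged. At a common endpoint of two excursions we combine the two conclusions.

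For (S3), let $\gamma_1,\gamma_2$ be the particles of the two gaps. They meet at $v_1$. Suppose that $(v_0,v_2)$ contains no pinned time. If both ends of one of the gaps are switches of the same path, that path could have stayed on the particle of this gap, contrary to minimality. Otherwise $v_0$ and $v_2$ are switches of the same path. This path could have stayed on $\gamma_1$ until $v_1$ and then on $\gamma_2$ until $v_2$. It would then have one switch in $[v_0,v_2]$ instead of at least two, again a contradiction. ∎

We now cut a system into *pieces*. First cut at the frame vertices, and cut the pinned path at $u$. A stint which passes through a cut counts as two stints. Call a gap *active* if the stints which it joins lie in different pieces. Cut at both ends of every active gap. This may make further gaps active, and we repeat the operation until nothing changes.

From now on, "vertex" refers only to vertices at which we have cut, and "gap" only to active gaps. A vertex is *fresh* if one of the particles at it has no earlier stint.

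The *diagram* of the system records the frame, the times of the vertices, and the following discrete data:

* the path on which each ordinary vertex lies;
* at each frame vertex, which carriers before it coincide with which carriers after it;
* at each vertex, which particle jumps and in which direction;
* for each gap, the vertices and carriers which it joins, and whether it is marked;
* the type of each piece, which is $=$ if its first and last carriers coincide and $\ne$ otherwise.

A diagram defines a graph. The edges are the pieces and the gaps. The nodes are the vertices, the initial point, the pinned point and the endpoints at time $t$.

For an edge $e$ of duration $w$, let $g_e=p_w$ if $e$ is a gap. If $e$ is a piece, let $g_e=\tau_w^=$ or $g_e=\tau_w^{\ne}$, according to its type. Let $y_e$ be the jump made at the end of $e$ by the particle which arrives along $e$, so that $y_e$ is $0$ or a unit vector. Put
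$$
G=\sum_z\prod_eg_e(z_{e^+}-z_{e^-}-y_e).
$$
Here $e^-,e^+$ are the initial and final nodes of $e$, and $z$ runs over all assignments of sites to the nodes which put the initial point at the origin. If $\mathcal T$ is a connected spanning subgraph, then summation over the leaves of a spanning tree gives
$$
G\le\prod_{e\in\mathcal T}\|g_e\|_1\prod_{e\notin\mathcal T}\|g_e\|_\infty.\tag{3.2}
$$

The *ends* of a system are its carriers at time $t$ and the carrier at the pinned point. Fix $t$, $k$, the presence or absence of a fork, and the pinning. For a function $F\ge0$ of the frame, let $S(F)$ be the expected sum of $F$ over all pairs (frame, ends) which belong to at least one system.

**Lemma 5.** *We have $S(F)\le\sum\int FW$. The sum is over the discrete data of the diagrams, and the integral is with respect to Lebesgue measure in the times of their vertices. The weight is*
$$
W=\Big(\frac D{2d}\Big)^{\#\text{vertices}}\mu^f\prod_{\text{marked gaps}}\min\{1,16D\mu w\}\cdot G,\tag{3.3}
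$$
*where $f$ is the number of fresh vertices and $w$ is the duration of the gap.*

*If there are no side paths, two variants hold. We may prescribe the site of the carrier at time $t$; this fixes the corresponding node in $G$. Or we may omit this carrier from the ends; the last piece, of duration $w$, then contributes the factor $\theta(w)$ instead of an edge.*

*Proof.* Step (i). List the stints of a particle in order of time. Two consecutive stints in different pieces are either adjacent at a cut or joined by an active gap. In both cases the first stint ends its piece and the second begins its piece.

Let $\mathcal P$ be a piece over $[s,s']$ with first carrier $\alpha$ and last carrier $\beta$. By the preceding observation, the stints of any particle in $\mathcal P$ are consecutive in its list. Such a particle has an earlier stint outside $\mathcal P$ only if it is $\alpha$, and a later stint outside $\mathcal P$ only if it is $\beta$.

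Call the first and last carriers of all pieces *special*. Every other particle is used in one piece only. Assign to $\mathcal P$ the parts of $\alpha$ and $\beta$ over $[s,s']$. If $\alpha\ne\beta$, then $\alpha$ has no stint after those in $\mathcal P$, and $\beta$ has none before those in $\mathcal P$. It follows that, for each special particle, its gaps and the intervals assigned to the various pieces do not overlap.

Step (ii). The diagram determines which special particles coincide. The ends are special, and so is the jumper at each vertex. We obtain an upper bound by summing over the diagram, the distinct special particles and their jumps at the vertices. Apply the Mecke equation to these particles and jumps. Each vertex gives the factor $(D/2d)\,dv$.

Given the special particles, associate with $\mathcal P$ the event that there is an infection path from $(\alpha,s)$ to $(\beta,s')$ whose other carriers belong to $\omega$. By Step (i), these events occur with disjoint witnesses in $\omega$. The BK inequality bounds the probability of this by the product of their probabilities.

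Step (iii). Each factor in this product depends only on the parts of special particles assigned to its piece. Fix the sites of all nodes. By Step (i) and the Markov property, the assigned parts and the gaps can now be integrated separately. A gap gives $p_w$, and the probability that it is marked is at most $\min\{1,16D\mu w\}$. A piece of type $=$ gives $\tau^=$.

Each special particle other than $\rho_0$ comes with a factor $\mu$. Its first stint either begins at a fresh vertex, or lies in a piece of type $\ne$ of which it is the last carrier. In the first case its earlier trajectory integrates to $1$ and the factor $\mu$ remains. In the second case it supplies the factor $\mu$ in (2.2), and the piece gives $\tau^{\ne}$. This proves (3.3).

The first variant needs no change. For the second, do not declare the last carrier of the last piece to be special, and use for that piece the event that its first carrier is connected to time $t$. ∎

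Gaps and loops will both be called *links*. If a diagram has $n$ links, it has at most $2n+1$ vertices and at most $4n+4$ pieces. The next lemma extracts a small factor for every link. This is where (S3) is needed, since two nearby particles meet repeatedly with a probability which is not small.

**Lemma 6.** *There is an absolute constant $\eta>0$ such that, with $\zeta=\mu^\eta$, every diagram with $n$ links satisfies*
$$
W\le K(K\zeta)^n\prod_{\text{links}}(1+w)^{1/16}\cdot G,\tag{3.4}
$$
*where $w$ is the duration of the link.*

*Proof.* Choose a *feeder* at each vertex. At an ordinary vertex it is the incoming carrier. At a frame vertex it is any particle at the vertex other than the one which carries the main path just before it. Either the feeder has no earlier stint, in which case the vertex is fresh, or it arrives along a link which ends at the vertex.

Call a link *good* if it is a marked gap or has duration at least $1/(20\mu)$. Starting from any link, go to its initial vertex, then to the link along which the feeder of that vertex arrives, and so on. Stop on reaching a good link or a fresh vertex.

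We claim that this procedure visits at most $20$ links. If not, there are $20$ consecutive links which are not good. Their $21$ vertices lie in an interval of length less than $1/\mu$, so at most three of them are frame vertices. The others form at most four runs of ordinary vertices joined by unmarked gaps. By (S3) such a run has at most four vertices, because five would give two disjoint open intervals which both contain the pinned time. Thus there are at most $19$ vertices, a contradiction.

At most three links begin at any vertex, and each link feeds at most one vertex. A given good link or fresh vertex is therefore reached from at most $3^{21}$ links. Consequently
$$
f+\#\{\text{good links}\}\ge3^{-21}n.
$$
For a marked gap, $\min\{1,16D\mu w\}\le(16D\mu w)^{1/16}$. For any other good link, $1\le(20\mu w)^{1/16}$. Now (3.4) follows from (3.3), with $\eta=3^{-21}/16$. ∎

It remains to sum over the diagrams with a given frame. At an ordinary vertex at most one gap ends and at most one begins. Joining gaps at ordinary vertices arranges them in *strings* $v_0<\dots<v_q$, $q\ge1$. Each ordinary vertex belongs to exactly one string. The vertices $v_0$ and $v_q$ may be frame vertices.

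We distribute the discrete data as labels, with at most $K^q$ choices for a string of $q$ gaps, $K$ choices for each frame vertex, and $K$ further choices. The frame and the set of strings, with their labels, determine the diagram. For an upper bound we integrate each $v_i$ with respect to
$$
\ell=\text{Lebesgue measure on }\mathbb R+\text{unit masses at the frame times}.
$$
Note that $\ell([x,x+1])\le4$ for all $x$.

A *cross gap* is a gap which joins an ordinary vertex of the main path to an ordinary vertex of a side path, both inside the same frame interval. A string which contains a cross gap is a *rung*.

Consider a string which is not a rung, and the first round of cutting in which one of its gaps was active. The closure of this gap contains the time of a cut made before that round. Indeed, if it contains no frame time, then both its ends lie on the same path, and they were separated by an earlier cut. Choose such a cut by some fixed rule, and say that the string *hangs* from it. This cut is a frame vertex, the pinned point, or a vertex of a string which had an active gap in an earlier round.

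The strings which are not rungs thus form forests, which hang from the frame vertices, the pinned point and the vertices of the rungs. Give a labelled string the weight
$$
(K\zeta)^q\prod_{i=1}^q(1+v_i-v_{i-1})^{-17/8},\tag{3.5}
$$
and give a forest the product of the weights of its strings.

**Lemma 7.** *The total weight of the nonempty forests which can hang from a given time is at most $K\zeta$. Including the empty forest, the total weight is at most $2$.*

*Proof.* Since $17/8>2$, we have, uniformly in $x$,
$$
\iint_{v\le x\le v'}(1+v'-v)^{-17/8}\ell(dv)\ell(dv')\le K,\qquad\int(1+|v-x|)^{-17/8}\ell(dv)\le K.
$$
Hence the strings with $q$ gaps, one of which covers $x$, have total weight at most $(K\zeta)^q$.

Let $y_j$ be the supremum over $x$ of the total weight of the forests of height at most $j$ hanging from $x$. A forest is a set of strings, with a forest hanging from each of their vertices. Therefore $y_0=1$ and
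$$
y_{j+1}\le\exp\Big[\sum_{q\ge1}(K\zeta)^qy_j^{q+1}\Big].
$$
For small $\mu$, the bound $y_j\le2$ implies $y_{j+1}\le1+K\zeta\le2$. ∎

We can now prove the two estimates which are used in the rest of the paper. They involve the hypothesis
$$
\|\tau_s\|_\infty\le L(1+s)^{-9/4},\tag{3.6}
$$
where for the moment $L$ is an arbitrary constant.

**Proposition 8.** *Let $0<u<t$.*

*(a) Suppose that $m(s)\le4e^{-rs}$ for $s\le\max\{u,t-u\}$, where $r\ge0$. Then*
$$
\tau_t\le\tau_u*\tau_{t-u}+\psi,\qquad\text{with }\psi\ge0,\quad\|\psi\|_1\le\varepsilon e^{-rt}.\tag{3.7}
$$
*If (3.6) also holds for these $s$, then $\|\psi\|_\infty\le\varepsilon(1+t)^{-9/4}$.*

*(b) Suppose that $m(s)\le4$ for $s\le t$. Then*
$$
EY_u\le m(u)\theta(t-u)+\int_{(0,t-u)}\theta(t-u-w)\,\nu(dw),\tag{3.8}
$$
*where the measure $\nu$ does not depend on $u,t,\lambda$, and $\int(1+w)^{1/16}\nu(dw)\le\varepsilon$.*

*Proof.* If $\rho$ is an ancestor of $\sigma$ at time $u$, then a minimal path through $(\rho,u)$ to $(\sigma,t)$ is a system pinned at $u$. We apply the two variants of Lemma 5. The diagrams without gaps contribute exactly the first terms on the right of (3.7) and (3.8).

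Every other diagram is a nonempty forest hanging from $u$. Apply (3.2) with $\mathcal T$ consisting of all the pieces. By (2.1) and Lemma 6, each gap then carries a factor
$$
K\zeta(1+w)^{-9/4+1/16}=K\zeta(1+w)^{-35/16}.\tag{3.9}
$$
In (a) the durations of the pieces add up to $t$, so the pieces give a further factor $e^{-rt}$. Since $35/16>17/8$, Lemma 7 yields the bound on $\|\psi\|_1$.

To bound $\|\psi\|_\infty$, fix the final site and remove the longest piece from $\mathcal T$. Each of the two remaining components contains a node with a fixed site, so (3.2) still applies. If there are $n$ gaps, the removed piece has duration at least $t/(2n+2)$. It therefore contributes at most $K^n(1+t)^{-9/4}$, and we conclude as before.

In (b), let $u+U$ be the time of the last vertex. The last piece contributes $\theta(t-u-U)$. Let $\nu$ be $K$ times the image under $U$ of the measure on nonempty forests given by the weights (3.9), with times allowed in all of $\mathbb R$. By translation invariance, $\nu$ does not depend on $u$. The closed gaps have a connected union which contains $u$, so $1+U\le\prod_{\text{gaps}}(1+w)$. Since $35/16-1/16=17/8$, the moment bound follows from Lemma 7. ∎

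**Proposition 9.** *Suppose that $m(s)\le4$ and (3.6) hold for $s\le t$. For systems with $k$ loops, with or without a fork or a pinned time,*
$$
S(F)\le K\int F\prod_{j=1}^k\Big[\varepsilon(1+b_j-a_j)^{-35/16}\Big].\tag{3.10}
$$
*Here each $b_j$ is integrated with respect to Lebesgue measure, and each $a_j$ with respect to Lebesgue measure plus a unit mass at $b_{j-1}$.*

*Proof.* The unit masses account for the frames in which $b_{j-1}$ and $a_j$ are the same vertex. Fix a frame.

Step (i). We bound $G$ in two ways. Choose one cross gap in each rung. In a given frame interval let $t_1<\dots<t_N$ be the endpoints, on the main path, of the chosen gaps. Put $t_0=a_j$. For a loop, put also $t_{N+1}=b_j$. Call the intervals $(t_{i-1},t_i)$ *sections*.

For the first bound, remove from the graph all gaps and the longest main piece in each loop interval. What remains is connected. If an interval of length $w$ is divided into $i$ pieces, then by (3.6) the longest one has $\|g_e\|_\infty\le Li^{9/4}(1+w)^{-9/4}$. Thus (3.2) gives
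$$
G\le K^{n+1}\prod_{\text{gaps}}(1+w)^{-9/4}\prod_{j=1}^k(1+b_j-a_j)^{-9/4}.\tag{3.11}
$$

For the second bound, keep the chosen gaps. Remove all other gaps and the longest main piece in each section. The graph is still connected: each side path is attached at $a_j$, the part of the main path around $t_i$, $1\le i\le N$, is attached to the side path by a chosen gap, and $b_j$ lies on the side path. Hence
$$
G\le K^{n+1}\prod_{\text{gaps not chosen}}(1+w)^{-9/4}\prod_{\text{sections}}(1+t_i-t_{i-1})^{-9/4}.\tag{3.12}
$$

Insert the geometric mean of (3.11) and (3.12) into (3.4), and write $\phi(w)=(1+w)^{-9/8}$. We find that $W$ is at most $K$ times the product of the following factors:

* $K\zeta(1+w)^{-35/16}$ for each gap which was not chosen;
* $K\zeta(1+w)^{-17/16}$ for each chosen gap and each loop;
* $\phi(t_i-t_{i-1})$ for each section.

Step (ii). By Lemma 7, summation over the forests gives at most a factor $2$ for each frame vertex, for the pinned point, and for each vertex of a rung.

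Next fix the $t_i$, and integrate over the other vertices of each rung, working inward toward its vertex $t_i$. Since $17/16>1$, each rung contributes at most $\sum_{q\ge1}2q\,2^{q+1}(K\zeta)^q\le K\zeta$. The factor $2q$ counts the choices of the distinguished gap and of its endpoint on the main path.

Finally integrate over the $t_i$. The fork contributes at most $\sum_N(K\zeta\int_0^\infty\phi)^N\le2$. Since $\phi*\phi\le K\phi$ on $[0,\infty)$, a loop of duration $w$ contributes at most
$$
K\zeta(1+w)^{-17/16}\sum_{N\ge0}(K\zeta)^N\phi^{*(N+1)}(w)\le K\zeta(1+w)^{-35/16}.
$$
This proves (3.10). ∎

## 4. The expected number of infected particles

We continue to assume $\lambda\le16D\mu$. Say that $\lambda$ is *balanced up to* $T$ if $\frac12\le m_\lambda(t)\le2$ for all $t\le T$. We first show that balance implies (3.6).

**Lemma 10.** *If $\lambda$ is balanced up to $t$ and (3.6) holds for $s\le t$, then for $0<u<t$,*
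$$
E\sum_{\sigma\in\xi_t}\big(n_u(\sigma)-1\big)\le\varepsilon,\qquad\|\tau_t-\tau_u*\tau_{t-u}\|_1\le\varepsilon.\tag{4.1}
$$

*Proof.* For $\sigma\in\xi_t$ choose a minimal path $\Gamma$ to $(\sigma,t)$. There are $n_u(\sigma)-1$ ancestors $\rho$ of $\sigma$ other than the carrier of $\Gamma$ at time $u$. For each of them choose a minimal path $\Gamma'$ to $(\sigma,t)$, pinned at $(\rho,u)$. Then $u$ lies in an excursion $(a_1,b_1)$ with $b_1<t$. Lemma 4 gives a system with one loop and with ends $\rho,\sigma$. Proposition 9, with $F=I[a_1<u<b_1]$, yields the first bound, because $35/16>2$.

Together with Lemma 3 this gives $m(u)m(t-u)-m(t)\le\varepsilon$. By (3.7),
$$
\|\tau_t-\tau_u*\tau_{t-u}\|_1\le2\|\psi\|_1+m(u)m(t-u)-m(t)\le\varepsilon.\qquad∎
$$

**Lemma 11.** *There is an $L=L(d,D)$ such that, for small $\mu$, if $\lambda$ is balanced up to $T$, then*
$$
\|\tau_t\|_\infty\le L(1+t)^{-9/4}\qquad\text{for }t\le T.\tag{4.2}
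$$

*Proof.* A hat denotes the Fourier transform, with variable $\kappa\in[-\pi,\pi]^d$. Take $J=10^5$ and $H=10J^2$, so that $H^{9/20}\le J$. Choose $T_1\ge1$ such that $\hat p_s(\kappa)\le\frac14$ for $s\ge T_1$ and $\|\kappa\|\ge1$. Choose an integer $M\ge2$ with $48\cdot2^{-M}M^{9/4}\le\frac13$. Finally, set
$$
L=\max\big\{2(1+MT_1)^{9/4},\ 18(2M)^{9/4}(HT_1)^{9d/20}\big\}.
$$
None of these choices involves $\mu$ or the constants of Section 3.

Step (i). Suppose that $s\le T$, that (4.2) holds on $[0,s]$, and that $H^iT_1\le s\le H^{i+1}T_1$ for some $i\ge0$. Write $\pi_s=\tau_s/m(s)$. We claim that
$$
|\hat\pi_s(\kappa)|\le\tfrac12\qquad\text{for }\|\kappa\|\ge J^{-i}.\tag{4.3}
$$
For $i=0$ this follows from (2.4) when $\mu$ is small.

For $i\ge1$, assume the claim for $s'=s/H$, and let $\|\kappa\|\ge J^{-i}$. Let $j\le J$ be the least positive integer with $j\|\kappa\|\ge J^{1-i}$. Then $j\kappa\in[-\pi,\pi]^d$, since either $j=1$ or $j\|\kappa\|<2$. The function $|\hat\pi_{s'}|^2$ is the characteristic function of a symmetric law, and $1-\cos jx\le j^2(1-\cos x)$. Therefore
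$$
\tfrac34\le1-|\hat\pi_{s'}(j\kappa)|^2\le J^2\big(1-|\hat\pi_{s'}(\kappa)|^2\big).
$$
It follows that $|\hat\pi_{s'}(\kappa)|^H\le e^{-15/4}$. Repeated use of (4.1) gives $\|\tau_s-\tau_{s'}^{*H}\|_1\le\varepsilon$, and hence $\|\pi_s-\pi_{s'}^{*H}\|_1\le\varepsilon$. This proves (4.3). Note that $J^{-i}\le(HT_1/s)^{9/20}$.

Step (ii). By the choice of $L$, (4.2) holds for $t\le\min\{T,MT_1\}$. It therefore suffices to derive it at a time $t\in(MT_1,T]$ from its validity on $[0,(1-1/M)t]$.

Put $s=t/M$. Applying Proposition 8(a) $M-1$ times, we obtain
$$
\|\tau_t\|_\infty\le m(s)^M\|\pi_s^{*M}\|_\infty+\varepsilon(1+t)^{-9/4}.
$$
By (4.1), $m(s)^{M-1}\le m((M-1)s)+\varepsilon\le3$, so $m(s)^M\le6$. Both steps use (4.2) only up to time $(M-1)s$. By Fourier inversion, (4.3) and Parseval's identity,
$$
\|\pi_s^{*M}\|_\infty\le(HT_1/s)^{9d/20}+2^{2-M}\|\pi_s\|_2^2\le(HT_1)^{9d/20}s^{-9/4}+2^{3-M}L(1+s)^{-9/4}.
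$$
Here we used $9d/20\ge9/4$. The choices of $M$ and $L$ now give
$$
\|\tau_t\|_\infty\le(L/3+L/3+\varepsilon)(1+t)^{-9/4}\le L(1+t)^{-9/4}.\qquad∎
$$

From now on $L$ has this value. If $\lambda$ is balanced up to $t$, Lemmas 10 and 11 give
$$
|m_\lambda(t)-m_\lambda(u)m_\lambda(t-u)|\le\varepsilon,\qquad0\le u\le t.\tag{4.4}
$$
Under the same assumption we also have
$$
m_{\lambda+h}(t)\le e^{-ht}m_\lambda(t)+\varepsilon,\qquad h\ge0.\tag{4.5}
$$
To see this, for $\sigma\in\xi_t$ let $l(\sigma)$ be the Lebesgue measure of $\{u<t:n_u(\sigma)=1\}$. Add marks at rate $h$. For $\sigma$ to remain infected, no new mark may fall on its unique ancestor at one of these times. The probability of this is $e^{-hl(\sigma)}$, which by convexity is at most $e^{-ht}+1-l(\sigma)/t$. The first bound in (4.1), averaged over $u$, gives $E\sum_\sigma(1-l(\sigma)/t)\le\varepsilon$, and (4.5) follows.

**Proposition 12.** *There is a $\lambda_*\in(0,8D\mu)$ such that*
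$$
|m_{\lambda_*}(t)-1|\le\varepsilon\qquad\text{for all }t\ge0.\tag{4.6}
$$
*For $0\le h\le\lambda_*$,*
$$
\tfrac12e^{-ht}\le m_{\lambda_*+h}(t)\le4e^{-ht/2}.\tag{4.7}
$$
*Moreover, $\lambda_*/\mu\to2Dq_d$ as $\mu\downarrow0$.*

*Proof.* Step (i). Consider the following subsets of $[0,8D\mu]$:
$$
\begin{aligned}
\Lambda_+&=\{\lambda:\text{for some }t,\ m_\lambda(t)>2\text{ and }m_\lambda>\tfrac12\text{ on }[0,t]\},\\
\Lambda_-&=\{\lambda:\text{for some }t,\ m_\lambda(t)<\tfrac12\text{ and }m_\lambda<2\text{ on }[0,t]\}.
\end{aligned}
$$
They are disjoint, and by Lemma 2 they are relatively open. By (2.5), $0\in\Lambda_+$. Put $t_1=1/(4D\mu)$. Then $1\le m_0\le e^{1/2}$ on $[0,t_1]$, and (4.5) gives $m_{8D\mu}(t_1)\le e^{-3/2}+\varepsilon<\frac12$. Thus $8D\mu\in\Lambda_-$. Since an interval is connected, some $\lambda_*\in(0,8D\mu)$ lies in neither set.

Write $m=m_{\lambda_*}$, and suppose that $T=\inf\{t:m(t)\notin[\frac12,2]\}$ is finite. If $m(T)=2$, then $\lambda_*\notin\Lambda_+$ implies that $m(u)=\frac12$ for some $u<T$. But then (4.4) gives $m(T)\le1+\varepsilon$. If $m(T)=\frac12$, then similarly $m(u)=2$ for some $u<T$, and (4.4) gives $m(T)\ge1-\varepsilon$. Both cases are impossible, so $\lambda_*$ is balanced up to every time.

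Let $\overline m$ and $\underline m$ be the supremum and the infimum of $m$. By (4.4) with $t=2u$, we have $\overline m^2\le\overline m+\varepsilon$ and $\underline m\le\underline m^2+\varepsilon$. Since $\underline m\ge\frac12$, this proves (4.6).

Step (ii). The lower bound in (4.7) follows from (2.3) and (4.6). For the upper bound let $h>0$, $m=m_{\lambda_*+h}$ and $T=2/h$. For $t\le T$ we have $m(t)\le1+\varepsilon\le4e^{-ht/2}$. Also, by (4.5), $m(T)\le e^{-2}+\varepsilon\le0.15$.

Let $t>T$, and assume the upper bound on $[0,\max\{T,t-T\}]$. Then (3.7), with $u=T$ and $r=h/2$, gives
$$
m(t)\le(0.15\cdot4e+\varepsilon)e^{-ht/2}\le4e^{-ht/2}.
$$
Induction over intervals of length $T$ completes the proof of (4.7).

Step (iii). Fix $0<s\le1/(4D)$ and take $t=s/\mu$. By (2.3), (4.5) with $\lambda=0$, and (4.6), we have $|e^{\lambda_*t}-m_0(t)|\le\varepsilon$. By (2.5), every limit point $x$ of $\lambda_*/\mu$ therefore satisfies $|e^{xs}-1-2Dq_ds|\le Ks^2$. Letting $s\downarrow0$ gives $x=2Dq_d$. ∎

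## 5. Survival for $\lambda<\lambda_*$

For $\lambda<\lambda_*$ the estimates of Section 3 apply only while $m_\lambda$ remains bounded. To reach all times, we use a second moment which involves only the process at $\lambda_*$.

Let $\lambda=\lambda_*-h$ with $0\le h\le\lambda_*$. Give each particle three independent kinds of marks: kind $0$ at rate $\lambda$, and kinds $1$ and $2$ at rate $h$ each. The total rate is $\lambda_*+h\le16D\mu$. Let $\xi_t$ be the process which uses only marks of kind $0$. For $i=1,2$, let $\xi_t^{(i)}\subset\xi_t$ be the process which uses kinds $0$ and $i$. Each $\xi^{(i)}$ has recuperation rate $\lambda_*$.

**Proposition 13.** *For all $t\ge0$,*
$$
E\big[|\xi_t^{(1)}|\,|\xi_t^{(2)}|\big]\le K\min\{1+t,1/h\},\tag{5.1}
$$
*where $1/0=\infty$. Consequently*
$$
\theta_{\lambda_*-h}(t)\ge\frac1K\Big(h+\frac1{1+t}\Big).\tag{5.2}
$$

*Proof.* Step (i). The pairs $(\sigma,\sigma')\in\xi_t^{(1)}\times\xi_t^{(2)}$ with $\sigma=\sigma'$ contribute at most $m_{\lambda_*}(t)\le2$ to (5.1). We associate a system with each of the other pairs.

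Choose a minimal path $\Gamma_\sigma$ to $(\sigma,t)$ in the first process, by a rule which does not look at the marks of kind $2$. Choose a minimal path $\Gamma'$ to $(\sigma',t)$ in the second process. Since $\sigma\ne\sigma'$, their last excursion has the form $(a,t]$.

Let $\Pi$ be the set of times at which the carrier of $\Gamma_\sigma$ has a mark of kind $2$. The path $\Gamma'$ avoids such marks, so every point of $\Pi$ lies in an excursion.

Put $b_0=0$. If $b_{j-1}$ has been defined and $\Pi$ has a point in $(b_{j-1}+1/\mu,a)$, let $(a_j,b_j)$ be the excursion which contains the first such point. Otherwise put $k=j-1$ and $a_{k+1}=a$, and stop. This produces a frame with a fork. By Lemma 4 it belongs to a system with main path $\Gamma_\sigma$ and ends $\sigma,\sigma'$. By construction,
$$
\Pi\cap(b_{j-1}+1/\mu,a_j)=\emptyset\quad(j\le k+1),\qquad\Pi\cap(a_j,b_j)\ne\emptyset\quad(j\le k).\tag{5.3}
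$$
Here an interval is empty if its endpoints are in the wrong order.

Step (ii). Fix $\sigma$, and condition on everything except the marks of kind $2$ on the stints of $\Gamma_\sigma$. Then $\Pi$ is a Poisson process of rate $h$.

Consider the pairs (frame, $\sigma'$) for which there is a system with main path $\Gamma_\sigma$, with this frame, and with its fork ending at $\sigma'$. The set of these pairs is determined by the conditioning. Indeed, neither the stints of the side paths nor the gaps overlap a stint of $\Gamma_\sigma$ on the same particle.

For each such pair, the conditional probability of (5.3) is at most
$$
F=\prod_{j=1}^{k+1}e^{-h(a_j-b_{j-1}-1/\mu)^+}\prod_{j=1}^kh(b_j-a_j).
$$
Hence the left side of (5.1) is at most $2$ plus the sum over $k\ge0$ of $S(F)$, for systems with $k$ loops and a fork.

Step (iii). All pieces of these systems have recuperation rate $\lambda_*$. By (4.6) and Lemma 11, Proposition 9 applies for every $t$.

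Let $h>0$. Since $h\le8D\mu$, we have $1+1/\mu+1/h\le K/h$. In (3.10) integrate first over $a_{k+1}$. This gives at most $\min\{1+t,K/h\}$. Then integrate over $b_j$ and $a_j$ for $j=k,\dots,1$. Each pair gives at most
$$
\frac Kh\cdot\varepsilon h\int_0^\infty w(1+w)^{-35/16}\,dw\le\frac12 .
$$
Summation over $k$ proves (5.1). If $h=0$, only $k=0$ contributes, and the first integration alone gives the result.

Step (iv). Let $Z$ be the conditional expectation of $|\xi_t^{(1)}|$ given the paths of all particles and the marks of kind $0$. Then $EZ=m_{\lambda_*}(t)\ge\frac12$, and $EZ^2$ is the left side of (5.1). Also, $Z>0$ implies $\xi_t\ne\emptyset$. Therefore $\theta_\lambda(t)\ge(EZ)^2/EZ^2$, which gives (5.2). ∎

By (4.7) the infection dies out for $\lambda>\lambda_*$, and by (5.2) it survives for $\lambda<\lambda_*$. Thus
$$
\lambda_*=\lambda_c.\tag{5.4}
$$

## 6. Upper bounds for the survival probability

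Recall that $Y_u$ is the number of $B$-particles at time $u$ which have descendants at time $t$. The next lemma bounds how often survival can depend on a single particle. We then use (3.8) to show that, at a suitably chosen time $t$, this happens often.

**Lemma 14.** *For all $\lambda$ and $t$,*
$$
\theta(t)\ge\lambda\int_0^t\frac{P\{Y_u=1\}^2}{m(u)}\,du.\tag{6.1}
$$

*Proof.* Let $\mathcal G_u$ be generated by the entire paths of all particles and by the marks in $[0,u]$. Given $\mathcal G_0$, the event $\{\xi_t\ne\emptyset\}$ depends on the Poisson marks of finitely many particles.

An additional mark on $\rho$ at time $u$ destroys this event precisely when $\rho$ is the only particle counted by $Y_u$. Let $\Delta_u(\rho)$ be the conditional probability of the latter event given $\mathcal G_u$. The martingale representation for Poisson processes [LPb] gives
$$
\theta(t)\ge E\operatorname{Var}\big(I[\xi_t\ne\emptyset]\,\big|\,\mathcal G_0\big)=\lambda\int_0^tE\sum_\rho\Delta_u(\rho)^2\,du.
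$$
Now $\Delta_u(\rho)=0$ unless $\rho\in\xi_u$, and $E\sum_\rho\Delta_u(\rho)=P\{Y_u=1\}$. By the Cauchy–Schwarz inequality,
$$
P\{Y_u=1\}^2\le m(u)\,E\sum_\rho\Delta_u(\rho)^2.\qquad∎
$$

**Proposition 15.** *For $0\le h\le\lambda_c$ and $t\ge0$,*
$$
\theta_{\lambda_c-h}(t)\le\frac K{\lambda_c}\Big(h+\frac1{1+t}\Big).\tag{6.2}
$$

*Proof.* We may assume that $\lambda=\lambda_c-h\ge\lambda_c/2$, since otherwise (6.2) is trivial. Let $T$ be finite and at most $1/(100h)$. By (2.3) and (4.6), $m\le1.02$ on $[0,T]$. Put
$$
\Phi=\max_{s\le T}(1+s)\theta(s).
$$
The function $\theta$ is continuous, so the maximum is attained at some $t$. If $t\le1$, then $\Phi\le2$. Suppose that $t>1$. For all $s\le t$,
$$
\theta(s)\le\theta(t)\frac{1+t}{1+s}.\tag{6.3}
$$

Average (3.8) over $u\in(0,t/10)$, and use (6.3). The first term is at most $(1.02/0.9)\theta(t)$. The part of the integral with $w<t/10$ is at most $\varepsilon\theta(t)$. The average of the remaining part is at most
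$$
\nu\big([t/10,\infty)\big)\frac{10}t\int_0^t\theta(s)\,ds\le\varepsilon(1+t)^{-1/16}\log(1+t)\,\theta(t)\le\varepsilon\theta(t).
$$
Thus the average of $EY_u$ is at most $\frac32\theta(t)$.

On the other hand $\{Y_u\ge1\}=\{\xi_t\ne\emptyset\}$, so that $EY_u\ge2\theta(t)-P\{Y_u=1\}$. The average of $P\{Y_u=1\}$ is therefore at least $\theta(t)/2$. By (6.1) and Jensen's inequality,
$$
\theta(t)\ge\frac{\lambda t}{10}\cdot\frac{\theta(t)^2}{4\cdot1.02}.
$$
Hence $\theta(t)\le41/(\lambda t)$, and $\Phi\le K/\lambda_c$.

This proves (6.2) for $t\le1/(100h)$. For larger $t$ it follows because $\theta$ is nonincreasing. ∎

*Proof of Theorem 1.* In view of (5.4), part (b) and the limits as $\mu\downarrow0$ are contained in Proposition 12. Part (a) follows from (5.2) and (6.2), and the case $t=\infty$ is obtained by taking limits.

For (c) let $\lambda=\lambda_c$. In this paragraph $c,C$ denote positive constants which may depend on $\mu$. Markov's inequality gives
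$$
P\{V>v\}\le\theta(t)+\frac1v\int_0^tm(s)\,ds\le\frac C{1+t}+\frac{2t}v .
$$
The choice $t=\sqrt v$ proves the upper bound in (1.3).

For the lower bound let $t\ge1$ and $X=\int_t^{2t}|\xi_s|\,ds$. Then $EX\ge t/2$. By (5.1) with $h=0$ we have $E|\xi_s|^2\le K(1+s)$, and hence $EX^2\le Kt^3$. Since $X=0$ when $\xi_t=\emptyset$, part (a) shows that for small $c$,
$$
E[X;X\le ct^2]\le ct^2\theta(t)\le t/4.
$$
By the Cauchy–Schwarz inequality,
$$
P\{V>ct^2\}\ge P\{X>ct^2\}\ge\frac{(t/4)^2}{EX^2}\ge\frac1{Kt}.
$$
This gives the lower bound in (1.3) for $v\ge c$, and by monotonicity for all $v\ge0$. ∎
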